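\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\DI}{\mathrm{DI}}
\renewcommand{\epsilon}{\varepsilon}

\title[Dimension of Dirichlet improvable vectors]{First-order asymptotics
for the dimension of Dirichlet improvable vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the set of $\epsilon$-Dirichlet improvable vectors in $\R^d$,
$d\ge2$, for an arbitrary norm. As $\epsilon\to0$ its Hausdorff dimension
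decreases to $d^2/(d+1)$. The order of the excess is known from work of
Cheung, Cheung and Chevallier, and Yang and Zhu. We determine the leading
coefficient in every dimension, for both Hausdorff and packing dimension.
For the supremum norm in the plane the dimension is
$4/3+4\sqrt2\,\epsilon/\pi^2+o(\epsilon)$. For $d\ge4$ the coefficient is
given by zeta values. The case $d=3$ is exceptional: the coefficient solves
a quadratic equation involving an integral over a space of lattices.
\end{abstract}
\maketitle

\section{Introduction}

Fix an integer $d\ge2$ and a norm $\|\cdot\|$ on $\R^d$, and let $V$ be the
volume of its unit ball. A vector $x\in\R^d$ is {\em $\epsilon$-Dirichlet
improvable} if, for every large real $T$, the system
\[
\|qx-p\|\le\epsilon T^{-1/d},\qquad 0<q\le T
\]
has a solution $(p,q)\in\Z^d\times\Z$. We write $\DI_\epsilon$ for the set
of such vectors. The intersection of all the sets $\DI_\epsilon$ is the set
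of singular vectors.

Cheung \cite{Ch} proved in 2011 that the singular vectors in the plane have
Hausdorff dimension $4/3$. Cheung and Chevallier \cite{CC} obtained the
value $d^2/(d+1)$ for all $d\ge2$. They also showed that for any $t>d$ and
small $\epsilon$,
\[
\epsilon^t\le\dim_H\DI_\epsilon-\frac{d^2}{d+1}\le C\epsilon^{d/2}.
\]
Das, Fishman, Simmons and Urba\'nski \cite[Question 6.5 of the arXiv
version]{DFSU} asked, for general matrices, how the Hausdorff and packing
dimensions depend on $\epsilon$. Recently, Yang and Zhu \cite{YZ} found the
sharp order of the excess for vectors, also in the weighted setting.

For badly approximable numbers, the corresponding order was found by
Kurzweil \cite{Ku} and the leading coefficient by Hensley \cite{He}.
Simmons \cite{Si} computed that coefficient in all dimensions. For
$\DI_\epsilon$, as far as we know, even the existence of a leading
coefficient was open for every $d$. We prove that it exists and compute it.
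Below, $\dim$ stands for either $\dim_H$ or the packing dimension $\dim_P$,
and $\zeta$ is the Riemann zeta function.

\begin{thm}\label{main}
As $\epsilon\to0$,
\[
\dim\DI_\epsilon=
\begin{cases}
\displaystyle\frac43+\frac{2\sqrt{2V}}{\pi^2}\,\epsilon+o(\epsilon)
&\text{if }d=2,\\[3mm]
\displaystyle\frac{d^2}{d+1}+\frac d{d+1}\,
\frac{V\zeta(d-1)}{\zeta(d)^2}\,\epsilon^d+o(\epsilon^d)&\text{if }d\ge4.
\end{cases}
\]
\end{thm}

The second formula is false for $d=3$. To state the correct one, take a
plane $P\subset\R^3$ through the origin, with its Euclidean area, and
$y\in P\setminus\{0\}$. The unimodular lattices in $P\times\R$ having
$(y,0)$ as a primitive vector form a homogeneous space of the stabilizer of
$(y,0)$. Let $\PP_y$ be its invariant probability measure. Let $\cD$ be the
event that, for every $T>0$, the lattice has a nonzero point in the box
\begin{equation}\label{box}
\{(b,h)\in P\times\R:\ \|b\|\le T^{-1/3},\ |h|\le T\}.
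\end{equation}
With $d\xi$ the surface measure on the Euclidean unit sphere, put
\[
J=\int_{S^2}\int_{\xi^\perp}\PP_y(\cD)\,dy\,d\xi .
\]

\begin{thm}\label{main-2}
Let $d=3$. Then $0<J<\infty$ and
\[
\dim\DI_\epsilon=\frac94+\frac34\gamma_3\,\epsilon^3+o(\epsilon^3),
\]
where $\gamma_3$ is the positive root of
$\zeta(3)^2\gamma^2=V\zeta(2)\gamma+J/9$.
\end{thm}

The exponents of $\epsilon$ in these theorems are not claimed as new. What
is new is the existence and the value of the coefficients. We have no closed
form for $J$.

The method resembles that of Liao and Rams \cite{LR}, who studied subexponentially
growing sums of partial quotients. They cut a continued fraction into
blocks, compare the contribution of a whole block to a covering sum with
that of one large partial quotient, and multiply the block sums. In the
critical case their bound on the dimension solves an equation in which the
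pole of $\zeta$ is balanced against a small factor. Our argument has a similar shape,
with ratios of consecutive best approximation denominators in place of
partial quotients. These ratios are not independent, so their convolution
lemma does not apply literally. Lemmas \ref{plane} and \ref{block} play an
analogous role.

Our blocks, which are runs of best approximations in a rational hyperplane,
come from \cite{Ch,CC}, as do the lattices $\Lambda_v$ below. They are also
the starting point of \cite{YZ}. Each block begins with one large jump. For
$d\ne3$ we show that almost all the weight of a block lies in the plane
spanned by that jump, where it can be summed exactly. Writing the dimension
as $d(d+\eta)/(d+1)$, this gives the asymptotic equation
\[
\eta\sim V\epsilon^d\,\zeta(d-1+d\eta)/\zeta(d)^2 .
\]
For $d=2$ the pole of $\zeta$ turns $\epsilon^2$ into $\epsilon$. For $d=3$
the rare blocks that fill a whole hyperplane contribute at the same order,
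and they produce $J$.

\section{Preliminaries}

We fix $\gamma>0$ and put
\[
\eta=\gamma\epsilon\ \ (d=2),\qquad \eta=\gamma\epsilon^d\ \ (d\ge3),
\qquad\sigma=d+\eta .
\]
The number $\epsilon$ is small in terms of $\gamma$ and any other fixed
data. Constants in $\ll$, $\asymp$ and $O$ depend only on $d$ and the norm,
unless a subscript says otherwise. The symbol $o(1)$ refers to
$\epsilon\to0$, uniformly in all lattices and integer vectors involved.
Note that $\epsilon^\eta=1+o(1)$. The Euclidean norm is $|\cdot|$.

Let $\Lambda\subset\R^d$ be a unimodular lattice with successive minima
$\lambda_1\le\dots\le\lambda_d$. We use freely the following facts
\cite{Ca}. One has $\prod\lambda_i\asymp1$, so
$1\ll\lambda_d\ll\lambda_1^{1-d}$. The minima of the dual lattice
$\Lambda^*$ satisfy $\lambda_i^*\asymp1/\lambda_{d+1-i}$. The ball of radius
$R$ contains $\asymp\prod(1+R/\lambda_i)$ lattice points. Let $\xi_1$ be a
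Euclidean shortest nonzero vector of $\Lambda^*$. Vectors of
$\Lambda\setminus\xi_1^\perp$ have norm $\gg\lambda_d$, and for
$R\gg\lambda_d$ the hyperplane $\xi_1^\perp$ contains
$O(R^{d-1}\lambda_d)$ lattice points of norm at most $R$.

\begin{lem}\label{count}
Let $C$ be a convex cone whose intersection with the unit ball has volume
$V_C$. For $R\gg\lambda_d$ and $0<\theta<1$, summing over primitive
$\alpha\in\Lambda\cap C$,
\[
\sum_{\|\alpha\|>R}\|\alpha\|^{-d-\theta}
=R^{-\theta}\Big(\frac{dV_C}{\zeta(d)\theta}+O(1)\Big).
\]
\end{lem}
\begin{proof}
For every $r>0$, the number of points of $C\cap\Lambda\setminus\xi_1^\perp$
of norm at most $r$ is $V_Cr^d+O(r^{d-1/2}\lambda_d^{1/2})$. Indeed, there
are none if $r/\lambda_d$ is small, and otherwise we tile by fundamental
domains of diameter $O(\lambda_d)$. By M\"obius inversion the number of
primitive ones is $V_Cr^d/\zeta(d)$, with the same error. For
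$r\gg\lambda_d$ this error absorbs the points of $\xi_1^\perp$. Partial
summation finishes the proof.
\end{proof}

Call a primitive $\alpha\in\Lambda$ {\em generic} if every point of
$\Lambda\setminus\R\alpha$ is at distance at least
$\epsilon\|\alpha\|^{-1/(d-1)}$ from $\R\alpha$. For $d=2$ all primitive
vectors are generic.

\begin{lem}\label{dual}
Let $d\ge3$.

{\rm(i)} The number of primitive $\alpha\in\Lambda\setminus\xi_1^\perp$
with $\|\alpha\|\le R$ that are orthogonal to a nonzero
$\xi\in\Lambda^*$ with $|\xi|\le Y$ is
$\ll R^{d-1}(Y\lambda_1^{2-d}+Y^{d-1})$.

{\rm(ii)} If $R\gg\lambda_1^{1-d}$, the number of non-generic primitive
$\alpha$ with $\|\alpha\|\asymp R$ is
$\ll\epsilon^{1/(d-2)}R^d+R^{d-1}\lambda_d$.
\end{lem}
\begin{proof}
Write $\Lambda/\alpha$ for the orthogonal projection of $\Lambda$ to
$\alpha^\perp$. Its dual is $\Lambda^*\cap\alpha^\perp$.

(i) We may assume $R\gg\lambda_d$. Given $\alpha$, choose $\xi$ as short as
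possible. Then $\Lambda\cap\xi^\perp$ projects to a corank one sublattice of
$\Lambda/\alpha$ of least covolume. Its minima are comparable to the first
$d-2$ minima of $\Lambda/\alpha$, so they are $\ll\lambda_d$. Hence all
minima of $\Lambda\cap\xi^\perp$ are $\ll R$, and this lattice has
$O(R^{d-1}/|\xi|)$ points of norm at most $R$. As $\xi$ and $\xi_1$ are
independent, $|\xi|\gg\lambda_2^*$. For $X\gg\lambda_2^*$ the number of dual
vectors with $|\xi|\le X$ is
\[
\ll\sum_{j=2}^d\frac{X^j}{\lambda_1^*\cdots\lambda_j^*}
\ll\sum_{j=2}^dX^j\lambda_1^{j-d}\ll X^2\lambda_1^{2-d}+X^d .
\]
Now sum over dyadic $X\ll Y$.

(ii) The lattice $\Lambda/\alpha$ has covolume $\asymp1/R$. If $\alpha$ is
not generic, its last minimum is $\gg\epsilon^{-1/(d-2)}R^{-1/(d-1)}$. So
(i) applies with $Y\asymp\epsilon^{1/(d-2)}R^{1/(d-1)}$, and it remains to
add the points of $\xi_1^\perp$.
\end{proof}

Let $\cQ$ be the set of primitive vectors $v=(p_v,q_v)\in\Z^d\times\N$. For
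$v\in\cQ$ put
\[
\hat v=p_v/q_v,\qquad\pi_v(p,q)=q_v^{1/d}(p-q\hat v),\qquad
\Lambda_v=\pi_v(\Z^{d+1}).
\]
The lattice $\Lambda_v$ is unimodular, and we denote its minima by
$\lambda_i(v)$. The fibres of $\pi_v$ in $\Z^{d+1}$ are the cosets of
$\Z v$. For $u,z\in\cQ$ and $g=(p_g,q_g)$,
\begin{equation}\label{change}
\pi_z(g)=\Big(\frac{q_z}{q_u}\Big)^{1/d}
\Big(\pi_u(g)-\frac{q_g}{q_z}\pi_u(z)\Big).
\end{equation}
We shall use the quantities
\begin{gather*}
W(v)=q_v^{-\sigma}\lambda_1(v)^{d\eta},\qquad
K(\alpha)=(\|\alpha\|/\epsilon)^{d/(d-1)},\\
R_*(u)=\epsilon^d\lambda_1(u)^{1-d},\qquad
R_0(u)=\epsilon^{-4}\lambda_1(u)^{1-d}.
\end{gather*}
When $u$ is fixed, the {\em mass} of a set of vectors $z$ is
$W(u)^{-1}\sum W(z)$.

If $H\subset\R^{d+1}$ is a rational hyperplane with primitive integer
normal $(a,b)\in\Z^d\times\Z$, put $|H|=|a|$. The hyperplanes through $v$
correspond to the pairs $\pm\xi$ of primitive vectors of $\Lambda_v^*$.
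Here $|\xi|=|H|q_v^{-1/d}$, and this is also the covolume of
$\pi_v(H\cap\Z^{d+1})$. Fix an enumeration of the rational hyperplanes. Let
$H_v$ be the first of those through $v$ for which $|H|$ is least, and put
\[
t(v)=\epsilon^{1-d}|H_v|q_v^{-1/d}\asymp\epsilon^{1-d}/\lambda_d(v).
\]

For $x\notin\mathbb Q^d$ let $v_n=(p_n,q_n)\in\cQ$ be its best
approximations, and let $r_n=\|q_nx-p_n\|$. Thus $q_0=1$,
$r_n=\operatorname{dist}(q_nx,\Z^d)$, and $q_{n+1}$ is the least $q\ge1$
with $\operatorname{dist}(qx,\Z^d)<r_n$. If $x\in\DI_\epsilon$, then
\begin{equation}\label{di}
r_j\le\epsilon q_{j+1}^{-1/d}
\end{equation}
for all large $j$. A {\em chain} is a string $v_n,\dots,v_m$, with $n\ge1$,
of best approximations of some $x$ for which \eqref{di} holds for all
$j\ge n-1$. The following facts are essentially in \cite{Ch,CC}.

\begin{lem}\label{chain}
Let $u,w,\dots,z$ be a chain, where $z=w$ is allowed. Put
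$\alpha=\pi_u(w)$ and $k=q_w/q_u$.

{\rm(i)} $\alpha$ is primitive and $\|\alpha\|\le\epsilon k^{-1/d}(k+1)$.
Every member $v$ of a chain has $\lambda_1(v)\le2\epsilon$.

{\rm(ii)} $\|\pi_u(z)\|\le4\lambda_1(u)q_z/q_u$.

{\rm(iii)} If $\pi_u(z)=\pm a\alpha$ with $a\in\N$, then
$q_z/q_u\ge a(k-2)$.

{\rm(iv)} $u\in H_w$. If $w\in H_u$, then $H_w=H_u$.
\end{lem}
\begin{proof}
Let $u=v_n$. A further integer point $(p,q)$ in the triangle $0,u,w$ would
have $0<q<q_w$ and $\|qx-p\|<r_n$, which is impossible. So $\alpha$ is
primitive. Put $\rho=q_u^{1/d}r_n\le\epsilon k^{-1/d}$. By the triangle
inequality,
\begin{equation}\label{rho}
\big|\,\|\pi_u(z)\|-\rho q_z/q_u\big|\le\rho .
\end{equation}
This gives (iii) and the bound on $\|\alpha\|$. By \eqref{change},
$\|\pi_w(u)\|\le2\epsilon$. The same applies to $v_{n-1},v_n$, so (i)
holds.

Lift a shortest vector of $\Lambda_u$ to $(p,q)$ with $|q|\le q_u/2$. Then
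$r_{n-1}\le\|qx-p\|\le q_u^{-1/d}\lambda_1(u)+r_n/2$; for $q=0$ the first
inequality uses $r_{n-1}\le\epsilon$. Hence $\rho\le2\lambda_1(u)$, and
\eqref{rho} gives (ii).

Vectors of $\Lambda_w$ outside $\pi_w(H_w)$ have norm $\gg1$, so $u\in H_w$.
If also $w\in H_u$, both hyperplanes contain $u$ and $w$, and they coincide
by minimality.
\end{proof}

A two-term chain $u,w$ is a {\em jump} if $w\notin H_u$. For a jump we always
write $\alpha=\pi_u(w)$, $k=q_w/q_u$ and $K=K(\alpha)$. Then
\begin{equation}\label{jump}
\|\alpha\|\gg\lambda_d(u),\qquad k-2\ge(1-O(\epsilon))K,\qquad
K\gg1/\epsilon .
\end{equation}
The jump is {\em far} if $\|\alpha\|>R_0(u)$, and {\em near} otherwise. Let
$\cB(w)$ be the set of endpoints of chains that start at $w$ and stay in
$H_w$. Let $\cS(u)$ be the set of endpoints $z$ of chains $u,w,\dots,z$ in
which $u,w$ is a jump and $w,\dots,z\in H_w$. These chains are our blocks.

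We first compute the contribution of planes. Suppose that $z\in\cQ$ and
$\pi_u(z)=a\alpha$, with $a\in\N$ and $\alpha$ primitive. Let $L$ be the
span of $u$ and $z$, and let $\kappa=q_z/(aq_u)$. By \eqref{change},
$\pi_z(L\cap\Z^{d+1})$ is generated by a vector of norm
\begin{equation}\label{ell}
\ell(z)=\|\alpha\|(a\kappa)^{1/d-1}
=\epsilon\big(a\kappa/K(\alpha)\big)^{1/d-1}.
\end{equation}
If $\alpha$ is generic, \eqref{change} also gives
\begin{equation}\label{off}
\|\pi_z(g)\|\ge\epsilon^{1-1/(d-1)}\big(a\kappa/K(\alpha)\big)^{1/d}
\qquad(g\in\Z^{d+1}\setminus L).
\end{equation}
Let $\mathcal P(u)$ be the set of such $z$ with $\|\alpha\|>R_0(u)$ and
$\kappa\ge K(\alpha)$. Put
\[
A=\lim_{\epsilon\to0}\frac{V\epsilon^d\zeta(d-1+d\eta)}{\zeta(d)^2\eta}
=\begin{cases}V/(2\zeta(2)^2\gamma^2)&\text{if }d=2,\\
V\zeta(d-1)/(\zeta(d)^2\gamma)&\text{if }d\ge3.\end{cases}
\]

\begin{lem}\label{plane}
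If $\lambda_1(u)\le1$, then
\[
\sum_{z\in\mathcal P(u)}q_z^{-\sigma}\ell(z)^{d\eta}=(A+o(1))W(u).
\]
This remains true if we only require $\kappa\ge(1-O(\epsilon))K(\alpha)$.
It also remains true if we add the conditions that $\alpha$ is generic,
$\|\alpha\|\le MR_0(u)$, $a\le M$ and $\kappa\le MK(\alpha)$, for a large
enough $M=M(\epsilon)$.
\end{lem}
\begin{proof}
Choose $w_0$ with $\pi_u(w_0)=\alpha$. The vectors $z$ over $a\alpha$ are
the $aw_0+ju$ with $\gcd(a,j)=1$. So $\kappa$ takes $\phi(a)$ values in each
half-open unit interval, where $\phi$ is Euler's function. The summand is
$q_u^{-\sigma}\|\alpha\|^{d\eta}(a\kappa)^{-d-d\eta}$. Summing over $\kappa$
and $a$ gives
\[
(1+o(1))\,q_u^{-\sigma}\,\frac{\zeta(d-1+d\eta)}{(d-1)\zeta(d)}\,
\epsilon^d\|\alpha\|^{-d-\theta},\qquad\theta=\frac{d\eta}{d-1}.
\]
Apply Lemma \ref{count}, noting that
$R_0(u)^{-\theta}=(1+o(1))\lambda_1(u)^{d\eta}$. Changing the lower limit of
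$\kappa$ costs a factor $1+O(\epsilon)$. By Lemma \ref{dual}(ii), the
non-generic $\alpha$ contribute a proportion $o(1)$. For fixed $\epsilon$,
the relative tails of the three sums tend to zero as $M\to\infty$, uniformly
in $u$.
\end{proof}

The {\em weight} of a set of jumps from $u$ is $W(u)^{-1}\sum q_w^{-\sigma}$.
Let $\cJ_R$ be the set of jumps from $u$ with $R<\|\alpha\|\le2R$. Write
$R_*=R_*(u)$ and $\omega_R=\epsilon^d(R_*/R)^\eta$.

\begin{lem}\label{jumps}
{\rm(i)} The jumps with $\|\alpha\|\le R_*$ have weight $O(\epsilon^d)$. For
$R\ge R_*$, the set $\cJ_R$ has weight $O(\omega_R)$. Hence all jumps have
weight $O(\epsilon^d/\eta)$, and near jumps have weight
$O(\epsilon^d\log(1/\epsilon))$.

{\rm(ii)} Let $d\ge3$, $R\ge R_*$ and $0<t\le\infty$. The jumps in $\cJ_R$
with $t(w)\le t$ have weight
\[
\ll\omega_R\min\big\{1,\ t(R_*/R)^{1/2}+\epsilon^{d(d-2)}t^{d-1}\big\}.
\]
If we also require $k\ge sK$, where $s\ge1$, this bound gains a factor
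$s^{-1}$.

{\rm(iii)} For $d\ge3$, the far jumps with non-generic $\alpha$ have weight
$O(\epsilon^{1/(d-2)}\epsilon^d/\eta)$.
\end{lem}
\begin{proof}
Write $\lambda_1=\lambda_1(u)$. There are $O(R^d)$ possible $\alpha$ of norm
at most $2R$, and for each of them the values of $k$ differ by integers.
Lemma \ref{chain}(ii) gives $k\gg\|\alpha\|/\lambda_1$. Summing over dyadic
$R\le R_*$, we get
\[
\sum_RR^d(R/\lambda_1)^{1-\sigma}\ll\epsilon^d\lambda_1^{d\eta}.
\]
For $R\ge R_*$ we use $k\gg K$ instead, and
$R^dK^{1-\sigma}\ll\omega_R\lambda_1^{d\eta}$. This proves (i). Together
with Lemma \ref{dual}(ii), it proves (iii).

For (ii), consider jumps with $k\asymp sK$. As $H_w$ contains $u$ and $w$, it
gives a dual vector of $\Lambda_u$ orthogonal to $\alpha$, of length
$t(w)\epsilon^{d-1}k^{1/d}$. By Lemma \ref{dual}(i), the number of possible
$\alpha$ is
\[
\ll R^d\Big(ts^{1/d}(R_*/R)^{(d-2)/(d-1)}
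+\epsilon^{d(d-2)}t^{d-1}s^{(d-1)/d}\Big),
\]
and it is also $O(R^d)$. Each $\alpha$ contributes $O((sK)^{1-\sigma})$ to
$\sum k^{-\sigma}$. Since $1-d+(d-1)/d\le-1$, summing over dyadic $s$
proves (ii).
\end{proof}

We now bound the rest of a block. Let
\[
\cN(w)=\{z\in\cQ:\ q_z\ge q_w,\ \|\pi_w(z)\|\le4\lambda_1(w)q_z/q_w\}.
\]
This set contains every chain starting at $w$. Let $E\ni w$ be a rational
subspace of dimension $j+1$, and let $D$ be the covolume of
$\pi_w(E\cap\Z^{d+1})$. Counting projections and then fibres, we get, for
$m\ge1$,
\begin{equation}\label{sub}
\#\{z\in E\cap\cN(w):q_z\le mq_w\}
\ll m^j+m^{j+1}\lambda_1(w)^j/D\ll m^{j+1}.
\end{equation}
In particular,
\begin{equation}\label{crude}
\sum_{z\in\cB(w)}(q_z/q_w)^{-\sigma}\ll1/\eta .
\end{equation}
Call $z$ {\em regular} if
$\lambda_1(z)^{d-1}\lambda_d(z)\ge\epsilon^{d-1/2}$. By \eqref{jump}, every
jump from a regular $u$ has $\|\alpha\|\gg\epsilon^{-1/2}R_*(u)$.

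\begin{lem}\label{block}
Let $d\ge3$. There are $\beta>2$ and $c_1>0$, depending only on $d$, with
the following property. For every member $w$ of a chain there is a rational
subspace $E_w\ni w$ of dimension $d-1$ such that
\[
\sum_{z\in\cB(w)\setminus E_w}(q_z/q_w)^{-\sigma}\ll G(w)/\eta,\qquad
G(w):=\min\{1,t(w)^{-\beta}\}.
\]
The part of this sum over irregular $z$ is $\ll\epsilon^{c_1}G(w)/\eta$.
\end{lem}
\begin{proof}
Write $H=H_w$, $t=t(w)$ and $\beta_0=2+(d-2)/(d-1)^2$. The lattice
$\pi_w(H\cap\Z^{d+1})$ has covolume $t\epsilon^{d-1}$, so its last minimum
$\lambda$ satisfies $\lambda\gg\epsilon t^{1/(d-1)}$. Let $E=E_w$ be spanned
by $w$ and by lifts of vectors realizing its first $d-2$ minima.

We first bound the sum by $O(\eta^{-1}\min\{1,t^{-\beta_0}\})$. By
\eqref{crude} we may assume $t>1$. A chain from $w$ to $z\notin E$ has a
first step $v,v'$ with $v\in E$ and $v'\in H\setminus E$. Put $m=q_v/q_w$
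and $k'=q_{v'}/q_v$. Since $\lambda_1(v')\le2\epsilon$ and $\eta t\ll1$,
\eqref{sub} gives
\begin{equation}\label{tail}
\sum_{z\in H\cap\cN(v')}(q_z/q_{v'})^{-\sigma}
\ll\eta^{-1}t^{-1}(mk')^{1/d}.
\end{equation}
The lattice $\pi_v(H\cap\Z^{d+1})$ has covolume $t\epsilon^{d-1}m^{-1/d}$.
By \eqref{change}, its vectors outside $\pi_v(E)$ have norm
$\gg m^{1/d}\lambda$. Its last minimum is $\ll m^{1/d}\lambda$. To see this,
apply \eqref{change} to $w$ and to lifts $g$ of the minima of
$\pi_w(H\cap\Z^{d+1})$ with $0\le q_g<q_w$, and use $v\in\cN(w)$.

Thus $\|\pi_v(v')\|\asymp\epsilon\rho$ requires
$\rho\gg t^{1/(d-1)}m^{1/d}$, and it leaves $O(\rho^{d-1}m^{1/d}/t)$ choices
for $\pi_v(v')$. For each choice, Lemma \ref{chain}(i) gives
$k'\gg\rho^{d/(d-1)}$. Multiply \eqref{tail} by $(k')^{-\sigma}$ and sum
over $v'$, with $\rho$ dyadic. The result is
\[
\ll\eta^{-1}t^{-2}m^{2/d}\sum_\rho\rho^{-(d-2)/(d-1)}
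\ll\eta^{-1}t^{-\beta_0}m^{1/(d-1)} .
\]
By \eqref{sub}, the sum of $m^{-\sigma+1/(d-1)}$ over $v\in E\cap\cN(w)$ is
$O(1)$. This proves the bound.

Next we count irregular vectors. The map
$g\mapsto(\pi_w(g)/\lambda_1(w),q_g/q_w)$ takes $H\cap\Z^{d+1}$ to a lattice
of rank $d$ with first minimum $\gg1$ and covolume
$\Delta=t\epsilon^{d-1}\lambda_1(w)^{1-d}\gg1$. Let $z\in\cB(w)$ with
$q_z/q_w\asymp m$. Its image has length $\asymp m$. Since $H_z=H$, we have
$\lambda_d(z)\asymp m^{1/d}/(t\epsilon^{d-1})$, and the shortest vectors of
$\Lambda_z$ lie in $\pi_z(H)$. By \eqref{change}, some lattice point lies
off the line through the image of $z$, at distance
$O(m^{-1/d}\lambda_1(z)/\lambda_1(w))$ from it. If $z$ is irregular, the
$(d-1)$-th power of this distance is $\ll\epsilon^{d-1/2}\Delta/m$. So after
rescaling by $\Delta^{-1/d}$, the image of $z$ is not generic.

Use Lemma \ref{dual}(ii) when $m\ge\Delta$, and \eqref{sub} when $m<\Delta$.
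In both cases there are $O(\epsilon^{1/(d-2)}m^d+m^{d-1})$ such $z$. The
irregular part of the sum is therefore $O(\epsilon^{1/(d-2)}/\eta)$. The
lemma follows with $\beta=(2+\beta_0)/2$, by taking a weighted geometric
mean of the two bounds.
\end{proof}

The next two lemmas concern $d=3$. Let $\cM$ be the space of triples
consisting of a plane $P\subset\R^3$ through the origin, a unimodular
lattice $\Gamma\subset P\times\R$, and a primitive vector $(y,\tau)$ of
$\Gamma$, called the mark. Let $\nu$ be the measure $d\xi\,dy\,d\PP_y$ on
the triples with $P=\xi^\perp$ and $\tau=0$. We regard $\cD$ as a closed set
of such triples, so that $J=\nu(\cD)$. For $f\in C_c(\cM)$ the function
\[
\bar f(P)=\int_P\int f(P,\Gamma,(y,0))\,d\PP_y(\Gamma)\,dy
\]
is continuous.

We use the equidistribution of long closed horocycles in the following
standard form (see \cite{EM,St}). As $\lambda\to\infty$, the lattices
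\begin{equation}\label{horo}
\{(\lambda(m+nx),n/\lambda):m,n\in\Z\},\qquad x\in I,
\end{equation}
equidistribute for Haar measure in the space of unimodular lattices of
$\R^2$, uniformly over intervals $I$ of length bounded below.

\begin{lem}\label{equi}
Let $\Gamma_0\subset P\times\R$ be a unimodular lattice with a primitive
vector $(0,\tau)$, $\tau>0$. Let $\lambda$ be the Euclidean first minimum of
its projection $\Lambda$ to $P$. Put
$\Gamma_y=\{(b+hy/\tau,h):(b,h)\in\Gamma_0\}$. For $f\in C_c(\cM)$,
\[
\int_Pf(P,\Gamma_y,(y,\tau))\,dy-\bar f(P)\longrightarrow0
\]
as $\lambda\to\infty$, uniformly in $P$ and $\Gamma_0$.
\end{lem}
\begin{proof}
Identify $P$ isometrically with $\R^2$ so that $\Lambda$ has a basis
$(\lambda,0)$, $(x_0\lambda,1/(\tau\lambda))$. Then $\tau\lambda^2\ll1$. Only
$|y|\asymp_f1$ matters. The shear
$(b,h)\mapsto(b,h-\tau\langle b,y\rangle/|y|^2)$ tends to the identity and
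moves the mark to $(y,0)$. So we may apply it to $\Gamma_y$.

Let $y^\perp$ be $y$ turned through a right angle. Use the basis $(y,0)$,
$(y^\perp/|y|^2,0)$, $(0,1)$ of $P\times\R$. A lattice marked by $(y,0)$ is
then described by a unimodular lattice $\Delta\subset\R^2$, from the last
two coordinates, and a homomorphism $\chi:\Delta\to\R/\Z$, from the first.
Under $\PP_y$, the lattice $\Delta$ is Haar distributed and $\chi$ is
uniform. For our lattice, $b\in\Lambda$ gives the point
\[
\delta=(\delta_1,\delta_2)
=\big(\langle b,y^\perp\rangle,-\tau\langle b,y\rangle/|y|^2\big)
\in\Delta_y,\qquad\chi(\delta)=\langle b,y\rangle/|y|^2+\psi(b),
\]
where $\psi$ does not depend on $y$.

Write $y=y_2(s,1)$. Then $\Delta_y$ is the image of \eqref{horo}, with
$x=x_0-s/(\tau\lambda^2)$, under a matrix tending to
$\operatorname{diag}(\pm y_2,\pm1/y_2)$. When $s$ runs through a fixed
interval, $x$ runs through an interval of length bounded below. Hence
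$(y,\Delta_y)$ equidistributes for the product of Lebesgue and Haar measures.

For fixed $r$, replacing $y$ by $y/(1+r\tau)$ changes $dy$ and $\Delta_y$
negligibly and adds $-r\delta_2$ to $\chi(\delta)$. So every weak limit of
the distribution of $(y,\Delta_y,\chi)$ is invariant under this linear flow
on the torus of $\chi$'s. The flow is uniquely ergodic unless $\Delta$ has a
nonzero vector with $\delta_2=0$, which is a null event. The limit is
therefore $dy\,d\PP_y$.
\end{proof}

Let $H\ni u$ be a rational hyperplane in $\R^4$, and let
$P=\{p:(p,0)\in H\}$. For $(x,1)\in H$ define
\[
\Phi_x(p,q)=\big(\epsilon^{-3}|H|(p-qx),\ \epsilon^6|H|^{-3}q\big).
\]
Then $\mathfrak m(u,H,x)=(P,\Phi_x(H\cap\Z^4),\Phi_x(u))$ belongs to $\cM$.
The map $\Phi_x$ turns the inequalities $\|qx-p\|\le\epsilon T^{-1/3}$,
$|q|\le T$ into the box \eqref{box} with parameter $\epsilon^6|H|^{-3}T$. Put
\[
X=|H|q_u^{-1/3},\qquad h(z)=\epsilon^6|H|^{-3}q_z .
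\]
The mark has height $\tau=h(u)=\epsilon^6X^{-3}$.

\begin{lem}\label{deep}
Let $0\le f\in C_c(\cM)$ and $\lambda_1(u)\le1$. Summing over $H\ni u$ with
$X>1/\lambda_1(u)$, and over $z\in H\cap\cQ$ with $h(z)>\epsilon^{-12}$,
\[
\sum_{H,z}f(\mathfrak m(u,H,\hat z))W(z)
=\Big(\frac{\int f\,d\nu}{9\zeta(3)^2\gamma^2}+o(1)\Big)W(u).
\]
This remains true if we add the conditions
$\lambda_1(z)\ge\epsilon^3h(z)^{-1/6}$, $h(z)\le M$ and
$X\le M/\lambda_1(u)$, for a large enough $M=M(\epsilon,f)$.
\end{lem}
\begin{proof}
Fix $H$. Parametrize $x$ by the first component $y$ of $\Phi_x(u)$. The
lattices $\Phi_x(H\cap\Z^4)$ are then the $\Gamma_y$ of Lemma \ref{equi},
with $\lambda\gg\epsilon^{-3}X\lambda_1(u)>\epsilon^{-3}$.

Fix a small $\delta>0$ and cut $P$ into squares of side $\delta\tau$. On each
square the triple changes by a shear of size $O(\delta)$. Consider a square,
with centre $y_0$, on which $f$ does not vanish identically. Then
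$\Gamma_{y_0}$ lies in a compact set depending only on $f$. The vectors $z$
with $\hat z$ in this square are the primitive $(b,h)\in\Gamma_{y_0}$ with
$h>0$ and $b/h$ in a square of side $\delta$ centred at $0$; here $h=h(z)$.
By Lemma \ref{count}, for a norm equal to $h$ on this cone,
\[
\sum_{h>\epsilon^{-12}}h^{-3-3\eta/2}
=(1+o(1))\frac{2\delta^2}{3\zeta(3)\eta}.
\]

The lattice $\pi_z(H\cap\Z^4)$ has covolume $\epsilon^2h^{-1/3}$, so
$\lambda_1(z)\ll\epsilon h^{-1/6}$. Vectors of $\Lambda_z$ outside it have
norm $\gg1$. For $g\in H$, the projection of its image in $\Gamma_{y_0}$ to
$P$ along $(b,h)$ is $\epsilon^{-1}h^{-1/3}\pi_z(g)$. Hence
$\lambda_1(z)\gg\epsilon^2h^{-1/6}$ when $(b,h)$ is generic. By Lemma
\ref{dual}(ii), the non-generic vectors contribute a proportion $o(1)$.

As $q_z=q_uh/\tau$, we may thus replace $W(z)$ by
$q_u^{-\sigma}\tau^\sigma h^{-3-3\eta/2}$, with or without the condition on
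$\lambda_1(z)$. Sum over the squares, apply Lemma \ref{equi}, and let
$\delta\to0$ after $\epsilon\to0$. The contribution of $H$ is
\[
\frac{2\epsilon^6q_u^{-\sigma}}{3\zeta(3)\eta}\,
\big(\bar f(P)+o(1)\big)X^{-3-3\eta}.
\]
The hyperplanes correspond to the primitive pairs $\pm\xi\in\Lambda_u^*$,
with $X=|\xi|$ and $P=\xi^\perp$. The last minimum of $\Lambda_u^*$ is
$\asymp1/\lambda_1(u)$. Approximating $\bar f$ by step functions, we get from
Lemma \ref{count}
\[
\sum_H\bar f(P)X^{-3-3\eta}
=\frac{\lambda_1(u)^{3\eta}}{6\zeta(3)\eta}\Big(\int f\,d\nu+o(1)\Big).
\]
This proves the formula. For fixed $\epsilon$ the relative tails in $h$ and
$X$ are uniformly small as $M\to\infty$.
\end{proof}

We return to general $d$ and pass from block sums to dimensions.

\begin{lem}\label{upper}
Suppose that there are $\theta<1$ and a bounded function $F\ge1$ such that
$\sum_{z\in\cS(u)}F(z)W(z)\le\theta F(u)W(u)$ for every member $u$ of a
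chain. Then $\dim_P\DI_\epsilon\le d\sigma/(d+1)$.
\end{lem}
\begin{proof}
Let $\mathcal T(u)=\bigcup_{i\ge0}\cS^i(u)$. The hypothesis gives
$\sum_{v\in\mathcal T(u)}W(v)<\infty$. By Lemma \ref{jumps}(i) and
\eqref{crude}, $\sum_{z\in\cS(v)}q_z^{-\sigma}\ll_{\epsilon,\gamma}W(v)$.
Hence $\sum_{v\in\mathcal T(u)}q_v^{-\sigma}<\infty$.

Rational affine hyperplanes have dimension $d-1<d^2/(d+1)$, so we may discard
them. By Lemma \ref{chain}(iv), every other $x\in\DI_\epsilon$ has infinitely
many jumps. Its best approximations from some $u$ on therefore lie in
$\mathcal T(u)$. Fix $u$. For $T\ge q_u$, every such $x$ is within
$\epsilon T^{-1/d}/q_v$ of some $\hat v$ with $v\in\mathcal T(u)$ and
$q_v\le T$. This ball is covered by $O((T/q_v)^d)$ balls of radius
$T^{-1-1/d}$. As $d<\sigma$, we need $O_{u,\epsilon,\gamma}(T^\sigma)$ balls
in all. So these $x$ form a set of upper box dimension at most
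$d\sigma/(d+1)$, and there are countably many $u$.
\end{proof}

\begin{lem}\label{lower}
Suppose that each $u\in\cQ$ with $\lambda_1(u)\le\epsilon$ has a finite set
of children in $\cQ$, of mass at least $1$, and that these sets are pairwise
disjoint. Suppose that, for some constant $C$, each child $z$ of each $u$
satisfies:

{\rm(a)} $C^{-1}\le\lambda_1(z)\le\epsilon$ and
$2\le q_z/q_u\le C\lambda_1(u)^{-d}$;

{\rm(b)} $\|\hat z-\hat u\|\le\epsilon\lambda_1(u)q_u^{-1-1/d}$;

{\rm(c)} for $q_u\le T<q_z$ there is a nonzero $(p,q)\in\Z^{d+1}$ with
$|q|\le T$ and $\|q\hat z-p\|\le\epsilon T^{-1/d}$.

\noindent Then $\dim_H(U\cap\DI_{\epsilon+2\epsilon^2})\ge d\sigma/(d+1)$ for
every nonempty open set $U$.
\end{lem}
\begin{proof}
Put $\rho(v)=\lambda_1(v)q_v^{-1-1/d}$. For a child $z$ of $u$ we have
\[
\rho(z)\le\|\pi_z(u)\|q_z^{-1-1/d}=\|\hat z-\hat u\|q_u/q_z\le\rho(u)/2 .
\]
So each branch of descendants converges to a point $x$ with
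$\|x-\hat v\|\le2\epsilon\rho(v)$ at all its vertices $v$. In (c) we have
$0<|q|<q_z$, and hence $\|q\hat z-p\|\ge q_z\rho(z)$. It follows that
$\|qx-p\|\le(1+2\epsilon)\|q\hat z-p\|$. Thus
$x\in\DI_{\epsilon+2\epsilon^2}$.

Along a fixed rational line, $\lambda_1(u)\to0$ as $q_u\to\infty$. So we can
choose a root all of whose branches converge in $U$. By disjointness, no
vector occurs twice among its descendants. Give the root measure $1$, and
divide the measure of each vertex among its children in proportion to $W$.
In the rest of the proof constants may depend on the tree. A vertex $z$
receives measure $O(W(z))=O(q_z^{-\sigma})$.

Given a small $r$, put $T=r^{-d/(d+1)}$ and stop each branch at its first
vertex $z$ with $q_z\ge T$. By (a), $q_z\asymp T$, and the limit of the
branch is within $O(r)$ of $\hat z$. Distinct such vertices satisfy
$\|\hat z-\hat z'\|\ge\lambda_1(z)q_z^{-1/d}/q_{z'}\gg r$. Therefore a ball of
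radius $r$ has measure $O(T^{-\sigma})=O(r^{d\sigma/(d+1)})$. The mass
distribution principle \cite{Fa} completes the proof.
\end{proof}

\section{Proofs}

\begin{proof}[Proof of Theorem \ref{main}]
We have $d\sigma/(d+1)=d^2/(d+1)+d\eta/(d+1)$. The coefficient in the theorem
is $d/(d+1)$ times the value of $\gamma$ for which $A=1$. So it suffices to
verify the hypotheses of Lemma \ref{lower} when $A>1$, and those of Lemma
\ref{upper} when $A<1$. We allow $d=3$ until the last step.

\smallskip
{\em Lower bound.} Let the children of $u$ be the $z\in\mathcal P(u)$ that
satisfy the additional conditions of Lemma \ref{plane}. By \eqref{ell} and
\eqref{off},
\begin{equation}\label{first}
\epsilon M^{-2}\le\lambda_1(z)=\ell(z)\le\epsilon,\qquad
\lambda_2(z)\ge\epsilon^{1-1/(d-1)} .
\end{equation}
So the children have mass $A+o(1)$, and (a) holds. Condition (b) follows from
\[
\|\alpha\|/\kappa\le\epsilon^{d/(d-1)}\|\alpha\|^{-1/(d-1)}
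\le\epsilon\lambda_1(u).
\]

The map $(p,q)\mapsto(p-q\hat z,q)$ takes $L\cap\Z^{d+1}$ to a lattice in
$\R\alpha\times\R$. If we measure length on $\R\alpha$ by $\|\cdot\|$, its
covolume is $D=q_u^{1-1/d}\|\alpha\|$. Put $T_u=\kappa q_u$. Then
$\|p_u-q_u\hat z\|=D/T_u$, and $\kappa\ge K(\alpha)$ means that
$D\le\epsilon T_u^{1-1/d}$. For $T\le T_u$ the vector $u$ satisfies (c). For
$T>T_u$, Minkowski's theorem gives a nonzero vector with $|q|\le T$ and
$\|p-q\hat z\|\le D/T\le\epsilon T^{-1/d}$.

Suppose that $z$ is a child of both $u$ and $u'\ne u$. By \eqref{first}, $z$
determines $L$, and hence $D$. Both $q_u$ and $q_{u'}$ are at most
$D^{d/(d-1)}$, while $T_u$ and $T_{u'}$ are at least
$(D/\epsilon)^{d/(d-1)}$. So the images of $u$ and $u'$ span a parallelogram
of area at most
\[
D\,(q_{u'}/T_u+q_u/T_{u'})\le2\epsilon D<D,
\]
which is impossible. Thus Lemma \ref{lower} applies when $A>1$.

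\smallskip
{\em Upper bound.} For each $z\in\cS(u)$ fix a block $u,w,\dots,z$, and let
$L$ be the span of $u$ and $w$. We have $W(z)\le q_z^{-\sigma}$, and
$\lambda_1(z)\le\ell(z)$ if $z\in L$. By Lemma \ref{chain}(iii),
\eqref{jump} and Lemma \ref{plane}, the $z\in L$ that follow a far jump have
mass at most $A+o(1)$.

If $d=2$, then $H_w=L$. By Lemma \ref{jumps}(i) and \eqref{crude}, the $z$
that follow a near jump have mass
$O(\epsilon^2\eta^{-1}\log(1/\epsilon))=o(1)$. Lemma \ref{upper} applies with
$F=1$ when $A<1$.

Let $d\ge3$ and $c=1/(8d)$. We divide $\cS(u)$ into three types. A vector $z$
is of type I if the jump is far, $\alpha$ is generic, $k\le\epsilon^{-c}K$
and $q_z\le\epsilon^{-c}q_w$. The other vectors are of type II if
$z\in E_w$, and of type III if $z\notin E_w$.

For type I we have $\|\pi_w(z)\|\le8\epsilon^{1-c}$, so \eqref{off}, applied
at $w$, forces $z\in L$. Then \eqref{ell} and \eqref{off} give
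$\lambda_1(z)\ge\epsilon^{1+2c}$, so $z$ is regular. Type I has mass at most
$A+o(1)$.

By \eqref{sub}, the sum of $(q_z/q_w)^{-\sigma}$ over $E_w\cap\cN(w)$ is
$O(1)$, and its part with $q_z>\epsilon^{-c}q_w$ is $O(\epsilon^c)$. By Lemma
\ref{jumps}, all jumps have weight $O(1/\gamma)$, while those that are near,
non-generic, or have $k>\epsilon^{-c}K$ have weight $o(1)$. Hence type II has
mass $o(1)$.

For type III we use Lemma \ref{block}. Sum Lemma \ref{jumps}(ii) over
$t=1,2,4,\dots$, using $\beta>2$ and $\min\{1,x\}\le x^{2/(d-1)}$. For
$R\ge R_*$ this gives
\begin{equation}\label{G}
\frac1{W(u)}\sum_{\cJ_R}q_w^{-\sigma}G(w)
\ll\omega_R\Big((R_*/R)^{1/2}+\epsilon^{2d(d-2)/(d-1)}\Big).
\end{equation}
Now sum over dyadic $R$, and add the jumps with $\|\alpha\|\le R_*$. The
$G$-weighted sum over all jumps is $O_\gamma(\epsilon^d)$. So type III has
mass $O_\gamma(1)$, and its irregular part has mass $o(1)$. If $u$ is
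regular, only $R\gg\epsilon^{-1/2}R_*$ occurs, and the mass of type III is
\begin{equation}\label{three}
\ll\gamma^{-1}\epsilon^{1/4}+\gamma^{-2}\epsilon^{d(d-3)/(d-1)} .
\end{equation}

In summary, for every $u$ the set $\cS(u)$ has mass $O_\gamma(1)$, and its
irregular part has mass $o(1)$. Take $F=1$ on regular vectors, and let $F$ be
a large constant, depending on $\gamma$, on irregular ones. We conclude:
\begin{equation}\label{crit}
\parbox{0.82\textwidth}{Lemma \ref{upper} applies if, for regular $u$, type
III has mass at most $B+o(1)$, where $A+B<1$.}
\end{equation}
For $d\ge4$, \eqref{three} allows $B=0$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-2}]
The box \eqref{box} has volume $\gg T^{1/3}$. By Minkowski's theorem it
contains a nonzero lattice point once $T\ge T_0$, for a constant $T_0$. It
contains $(y,0)$ when $T\le\|y\|^{-3}$. Hence $\PP_y(\cD)=1$ for small $y$,
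and $J>0$. Put $B_0=J/(9\zeta(3)^2\gamma^2)$, which for now may be infinite.
The equation for $\gamma_3$ is $A+B_0=1$.

\smallskip
{\em Lower bound.} Suppose that $A+B_0>1$. Let $\cD'\subset\cD$ consist of
the triples for which every box \eqref{box} has a nonzero lattice point in
its interior, and every lattice point of height $0$ is a multiple of the
mark. The latter condition holds $\nu$-almost everywhere. For $s<1$ the map
$(b,h)\mapsto(sb,s^{-2}h)$ multiplies $\nu$-measures by $s^2$. It sends the
box with parameter $s^{5/2}T$ into the interior of the box with parameter
$T$. It follows that $\nu(\cD')=J$.

Choose a compact $\mathcal K\subset\cD'$ with
$A+\nu(\mathcal K)/(9\zeta(3)^2\gamma^2)>1$. There are $N,\delta>0$ and a
neighbourhood of $\mathcal K$ in which every triple, with mark $(y,\tau)$,
has these properties:
\begin{itemize}
\item $\|y\|\le N$;
\item every box with $T>0$ and $T\ge|\tau|$ contains a nonzero lattice point;
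\item every lattice point with $\|b\|\le N$ and $|h|\le\delta$ is a multiple
of the mark.
\end{itemize}
For the second property, use the mark when $T\le N^{-3}$, Minkowski's theorem
when $T\ge T_0$, and compactness in between. Take $f\in C_c(\cM)$ supported
in this neighbourhood, with $0\le f\le1$ and $f=1$ on $\mathcal K$.

Keep the children of $u$ constructed above. Add, as children of a second
kind, the $z$ that occur with $f>0$ in the restricted sum of Lemma
\ref{deep}. They satisfy (a). They satisfy (b) because
\[
\|\hat z-\hat u\|=\epsilon^3\|y\|X^{-1}q_u^{-4/3}
\le N\epsilon^3\lambda_1(u)q_u^{-4/3},
\]
and they satisfy (c) by the second property.

For such a child,
$\lambda_2(z)\ll\epsilon^2h(z)^{-1/3}/\lambda_1(z)\le\epsilon$. By
\eqref{first}, it is not a child of the first kind of any vector. Moreover
$z$ determines $H$, since $\pi_z(H)$ is spanned by the first two minima of
$\Lambda_z$. If $z$ has parents $u$ and $u'$, then
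$\Phi_{\hat z}(u')=(y',\tau')$ with $\|y'\|\le N$ and
$0<\tau'\le\epsilon^6$. The third property gives $u'=u$. By Lemmas
\ref{plane} and \ref{deep}, the children of $u$ have mass greater than $1$.
So Lemma \ref{lower} applies.

\smallskip
{\em Upper bound.} By \eqref{three} and \eqref{crit}, Lemma \ref{upper}
applies for large $\gamma$. Comparing with the lower bound, we get
$J<\infty$. By \eqref{crit}, it remains to prove that, for regular $u$, type
III has mass at most $B_0+o(1)$.

By \eqref{G} and Lemma \ref{block}, near jumps contribute
$O_\gamma(\epsilon^{1/4}+\epsilon^3\log(1/\epsilon))$. Fix a large $N$. By
Lemma \ref{jumps}(ii), summed as in \eqref{G}, the jumps with $t(w)<1/N$,
$t(w)>N$ or $k>NK$ contribute
\[
O_\gamma(N^{-2}+N^{2-\beta}+N^{-1})+o(1).
\]
So consider far jumps with $1/N\le t(w)\le N$ and $k\le NK$. Their weight is
$O_{N,\gamma}(\epsilon^3)$, since $G(w)\ge N^{-\beta}$. Put $H=H_w$ and
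$t=t(w)$. Then $h(w)=t^{-3}$ and
\[
X=t\epsilon^2k^{1/3}\gg N^{-1}\epsilon^{-1/2}/\lambda_1(u),
\]
so $X>1/\lambda_1(u)$. The $z$ with $h(z)\le\epsilon^{-12}$ have
$q_z/q_w\le N^3\epsilon^{-12}$. By \eqref{sub}, their mass is
$O_{N,\gamma}(\epsilon^3\log(1/\epsilon))$.

Now let $h(z)>\epsilon^{-12}$. Let $x$ be a point defining the block, with
$u=v_n$ and $z=v_m$. For $n\le j<m$ and any $(p,q)$,
\begin{equation}\label{move}
\big|\,\|q\hat z-p\|-\|qx-p\|\,\big|\le r_j|q|/q_z .
\end{equation}
We draw three conclusions about $\mathfrak m(u,H,\hat z)$.

First, its mark satisfies $\|y\|\le2\epsilon^{-3}|H|r_n\le2t\le2N$ and
$0<\tau\le\epsilon^6$.

Second, a nonzero lattice point $(b,h)$ with $|h|<N^{-3}$ comes from a vector
with $|q|<q_w$, for which $\|qx-p\|\ge r_n$. By \eqref{move} and \eqref{rho},
\[
\|b\|\ge\tfrac12\epsilon^{-3}|H|r_n\gg t(K/k)^{2/3}\ge N^{-2}.
\]
By Mahler's criterion, the triples stay in a compact set depending only on
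$N$.

Third, fix $T>0$. For small $\epsilon$ there is $j$ with $n\le j<m$ and
$h(v_j)\le T<h(v_{j+1})$. We have $v_j\in H$. By \eqref{di} and \eqref{move},
$\Phi_{\hat z}(v_j)$ has height at most $T$ and first component of norm at
most $(1+T\epsilon^{12})T^{-1/3}$.

Consequently all limit points of these triples, as $\epsilon\to0$, lie in a
compact subset of $\cD$. Choose $0\le f\in C_c(\cM)$ equal to $1$ near this
subset, with $\int f\,d\nu\le J+1/N$. By Lemma \ref{deep}, the remaining $z$
have mass at most
\[
\frac{J+1/N}{9\zeta(3)^2\gamma^2}+o(1).
\]
Letting $\epsilon\to0$ and then $N\to\infty$ completes the proof.
\end{proof}

\section{Generalizations}

The same asymptotics hold locally, and when the Dirichlet constant
\[
\Theta(x)=\limsup_{T\to\infty}\ T^{1/d}\min_{1\le q\le T}
\operatorname{dist}(qx,\Z^d)
\]
is confined to a short interval. Write the formulas of Theorems \ref{main}
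and \ref{main-2} as $d^2/(d+1)+(c_d+o(1))\epsilon^{e_d}$, where $e_2=1$ and
$e_d=d$ for $d\ge3$.

\begin{thm}
Fix $0<\delta<1$ and a nonempty open set $U\subset\R^d$. Let $E_\epsilon$ be
the set of $x\in U$ that lie on no rational affine hyperplane and satisfy
$(1-\delta)\epsilon<\Theta(x)\le\epsilon$. Then
\[
\dim E_\epsilon=\frac{d^2}{d+1}+(c_d+o(1))\epsilon^{e_d}.
\]
\end{thm}
\begin{proof}
We have
$\DI_\epsilon\subset\{\Theta\le\epsilon\}\subset\DI_{\epsilon+\epsilon^2}$,
which gives the upper bound. By Lemma \ref{lower}, the lower bounds of
Section 3 hold for $U\cap\DI_\epsilon$. The points of this set outside
$E_\epsilon$ lie in $\DI_{(1-\delta/2)\epsilon}$ or on rational affine
hyperplanes. Since $c_d>0$, they form a set of strictly smaller Hausdorff
dimension when $\epsilon$ is small.
\end{proof}

Our proofs do not give the leading coefficient for weighted approximation or
for general matrices.

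\end{document}
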